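\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\bS}{\mathbb S}
\newcommand{\bL}{\mathbb L}
\DeclareMathOperator{\RS}{RS}
\DeclareMathOperator{\ord}{ord}
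\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}

\title{Explicit Reed--Solomon Codes over Every Field of Linear Size:\\
Subspace Designs and Efficient List Decoding up to Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\eps>0$ there is a constant $C$ such that, over \emph{every} finite field with at least $Cn$ elements, we can construct $n$ evaluation points whose Reed--Solomon codes come within $\eps$ of the generalized Singleton bound, at all rates $R$ and all list sizes. In particular, the list size at radius $1-R-\eps$ is at most $\lceil(1-R)/\eps\rceil$. Over fields of linear size, we find the list deterministically in time $O_\eps(1)\poly(n)$.

In fixed characteristic, the points come from a constant number of cosets of an additive subgroup and are strongly explicit. The codes are then also near-optimal subspace designs over any fixed subfield, such as $\F_2$.

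Alrabiah, Goyal and Guruswami obtained such codes over fields of size $n^{c}$, with $c$ doubly exponential in $1/\eps$. Yuan and Zhu reached linear size for prime fields. Our result removes the restriction on the field and covers binary fields in particular.
\end{abstract}

\section{Introduction}

A Reed--Solomon (RS) code records the values of a low-degree polynomial at prescribed points. For a set $A\subseteq\F_q$ of $n$ points, the code
\[
 \RS(A,k)=\{(f(\alpha))_{\alpha\in A}: f\in\F_q[X]_{<k}\}
\]
has rate $R=k/n$. Its alphabet needs at least $n$ symbols, and in applications it is often a binary field not much larger than that. We study how well such codes can be list decoded.

\paragraph{List-decoding capacity.}
For any evaluation points, the Guruswami--Sudan algorithm~\cite{GS99} decodes up to radius $1-\sqrt R$. The information-theoretic limit is $1-R$, and for lists of size $L$ it is the \emph{generalized Singleton bound} (GSB) $\frac{L}{L+1}(1-R)$~\cite{ST20}. Generic RS codes attain the GSB~\cite{BGM23}, and random ones approach it over fields of size $O(n)$~\cite{GZ23,AGL24}. These results supply neither the points nor a decoder.

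\paragraph{Explicit codes over extension fields.}
Alrabiah, Goyal and Guruswami~\cite{AGG26} supplied both. Their RS codes are subspace designs~\cite{GX13,GK16} over a subfield with at least $n$ elements, and therefore approach the GSB by a theorem of Chen and Zhang~\cite{CZ25}. The construction works in every characteristic, but its field has size $n^{c}$ with $c$ doubly exponential in $1/\eps$. Xing, Yuan and Zhu~\cite{XYZ26} adapted the method to algebraic geometry codes over constant alphabets. A different deterministic construction, over much larger fields, appears in~\cite{CGG26}.

\paragraph{Prime fields.}
Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26} introduced interpolation with \emph{hidden derivatives}. It decodes every RS code over a prime field up to capacity, with lists of polynomial size (see also~\cite{Jer26}). Yuan and Zhu~\cite{YZ26} then proved that simple evaluation sets in prime fields of size $O(n/\eps)$, such as intervals, give list size $\lfloor(1-R)/\eps\rfloor$.

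\paragraph{Small characteristic.}
The prime-field arguments derive a differential equation and use that it leaves its solutions very little freedom. This fails in small characteristic, where RS codes can have superpolynomial lists below capacity~\cite{BKR10,Zhu26,AGG26b}. To our knowledge, no explicit capacity-achieving RS codes were known in characteristic two over fields of size $n^c$ with $c$ independent of $\eps$, even without a decoder. This leaves the following question.
\begin{quote}
\emph{Does every finite field of size linear in $n$ carry an explicit RS code that approaches the GSB and can be decoded efficiently up to capacity?}
\end{quote}

\subsection{Our results}

We show that it does.

\begin{theorem}[Explicit RS codes over every field of linear size]\label{thm:main}
For every $0<\eps<1$ there is a constant $C$ with the following property. For all sufficiently large $n$ and every prime power $q\ge Cn$, of characteristic $p$ say, one can deterministically construct in time $O_\eps(1)\poly(q)$ a set $A\subseteq\F_q$ of $n$ points such that, for every $1\le k\le n$ and $R=k/n$:
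\begin{enumerate}
\item[(a)] For every $L\ge1$, the code $\RS(A,k)$ is $\bigl(\frac{L}{L+1}(1-R-\eps),L\bigr)$-average-radius list-decodable.
\item[(b)] At most $\lceil(1-R)/\eps\rceil$ codewords lie within distance $1-R-\eps$ of any word. They can be found deterministically in time $O_\eps(1)\poly(n,p,\log q)$.
\end{enumerate}
The exponents in both running times are absolute constants.
\end{theorem}

In fixed characteristic we also obtain the subspace-design property, with a much faster construction.

\begin{theorem}[Strongly explicit RS subspace designs]\label{thm:design}
Fix a finite field $\K$, an integer $r\ge1$ and $0<\eps<1$. There is a constant $C$ such that, for all sufficiently large $n$, every extension $\F_q$ of $\K$ with $q\ge Cn$ contains a set $A$ of $n$ points with the following properties. Its $i$-th point can be computed in time $\poly(\log q)$. For every $k$, the code $\RS(A,k)$ satisfies (a) and (b), and it is a subspace-design code over $\K$ with $\tau(r)\le R+\eps$. Implied constants may depend on $\K,r,\eps$.
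\end{theorem}

\begin{corollary}[Line decoding and proximity gaps]\label{cor:line}
Fix a prime $p$, a rate $R$ and $0<\eps<1-R$. For all large $n$ and every power $q\ge C_{p,\eps}n$ of $p$, there is a strongly explicit RS code over $\F_q$ of length $n$ and dimension $\lfloor Rn\rfloor$ that is $(1-R-\eps,O(t/\eps+\eps^{-3}),t)$-line-decodable for every $t\ge1$. At radius $1-R-\eps$ it has mutual correlated agreement for lines with error $O((n/\eps+\eps^{-3})/q)$.
\end{corollary}

\paragraph{Comparison with \cite{AGG26} and \cite{YZ26}.}
\begin{itemize}
\item \textbf{Field.} The field size in~\cite{AGG26} is $n^{O_\eps(1)}$, and~\cite{YZ26} treats only prime fields. We allow every field of size at least $Cn$.
\item \textbf{Decoding time.} The decoder in~\cite{YZ26} takes $p^{O_\eps(1)}$ operations. Our exponent does not depend on $\eps$.
\item \textbf{The constant.} Our $C$ is computable, but the proof uses compactness and gives no explicit bound on it. Over prime fields, the constant $O(1/\eps)$ of~\cite{YZ26} is far better. We leave open whether it can be matched in every characteristic.
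\item \textbf{The subfield.} The designs of~\cite{AGG26} are over a subfield of size at least $n$, while ours are over a fixed subfield. Some such restriction is necessary. If $\K\ne\F_q$ and $q/|\K|<k$, then $1$ and the trace polynomial span a two-dimensional $\K$-space of messages with all values in $\K$. Hence $\tau(2)<1/2$ forces $q\ge k|\K|$.
\end{itemize}

\subsection{Technical overview}

\paragraph{Evaluating on fibers.}
Take a rational function $\pi$ of degree $h$ and a constant-size set $B$ of values, each with $h$ preimages in $\F_q$. We evaluate on $\pi^{-1}(B)$. In small characteristic, $\pi$ is a subspace polynomial. We prove that the code is good as soon as $B$ avoids one hypersurface, which depends on neither $\pi$ nor $n$.

\paragraph{Certificates and decoding.}
Differentiate with respect to $t=\pi(X)$. If $f$ vanishes at a point above $b$, then $\sum_{j<m}(b-t)^jf^{[j]}$ vanishes there to order $m$. This is the hidden-derivative identity of~\cite{BCPZZ26}. It mentions only $b$, so we can interpolate on the $t$-line, where the problem has constant size. A \emph{certificate} is a chain of interpolation polynomials whose only common zeros are degenerate tuples of messages. No differential equation is ever solved.

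The decoder interpolates for a single message. A tensor-power argument shows that if infinitely many candidates survived, then tuples of them would contradict the certificate.

\paragraph{Why certificates exist.}
By the duality between divisors and curves, the only obstruction is a tuple of algebraic functions that imitates the derivatives of a bad list. We exclude such tuples when $B$ is transcendental. As in~\cite{YZ26}, a bad list produces a reduced basis with a gap in its degrees, and the problem becomes one about zeros of minors. The use of exterior powers and of a canonical destabilizing subspace goes back to proofs of the Subspace Theorem; see~\cite{FW94}.

The main new step is Lemma~\ref{lem:rigid}, which holds in every characteristic. The derivatives of the vector of minors generate an algebra of small transcendence degree, which is therefore independent of almost all of $B$. This plays the role of the automorphisms in~\cite{AGG26} that move few points. One interpolation uses the gap to show that most of the algebra has small height. A second uses hidden derivatives to show that the minors have no unexpected zeros.

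\subsection{Organization}
Section~\ref{sec:prelim} collects background, and Section~\ref{sec:main} derives the main results from the later sections. Sections~\ref{sec:cert} and~\ref{sec:decode} show that certificates give the combinatorial bounds and the decoder. Section~\ref{sec:exist} constructs certificates from a height inequality, which is proved in Section~\ref{sec:height}. Section~\ref{sec:maps} constructs the maps $\pi$.

\section{Preliminaries}\label{sec:prelim}

\subsection{List decoding and subspace designs}
Distances are relative Hamming distances. A code is \emph{$(\delta,L)$-average-radius list-decodable} if any $L+1$ distinct codewords have average distance greater than $\delta$ from any word. A code of length $n$ is a \emph{$\tau$-subspace-design code over $\K$} if every $\K$-subspace $\mathcal A$ of dimension at most $r$ satisfies
\[
 \sum_{i=1}^n\dim_\K\{a\in\mathcal A:a_i=0\}\le\tau(r)\,n\dim_\K\mathcal A .
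\]
Line decoding and mutual correlated agreement appear only in Corollary~\ref{cor:line} and are defined as in~\cite{AGG26}. We write $x_+=\max(x,0)$.

\subsection{Heights and vector bundles}
Let $\Bbbk$ be algebraically closed, and let $\Omega$ be an algebraic closure of $\Bbbk(t)$. A \emph{place} is a valuation $v$ of $\Omega$ extending $\ord_b$ for some $b\in\mathbb P^1(\Bbbk)$; we write $v\mid b$. If a place of a finite extension $K$ of $\Bbbk(t)$ has ramification index $e$, its extensions to $\Omega$ get total mass $e/[K:\Bbbk(t)]$. Thus the places above each $b$ have mass one, and $\int v(c)=0$ for $c\in\Omega^*$. The \emph{degree} of $c$ is $\max_{v\mid\infty}(-v(c))$.

We describe a vector bundle $\cE$ on the curve with function field $K$ by its generic fiber and its lattice at each place. Subspaces carry the induced lattices. For a nonzero vector $y$ over $\Omega$, let $v(y)$ be the least valuation of its coordinates in a basis of the lattice, and put $\hgt(y)=-\int v(y)$. For a plain tuple we use the trivial bundle. Degrees of bundles are divided by $[K:\Bbbk(t)]$, so the line through $y$ has degree $-\hgt(y)$.

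\begin{theorem}[{\cite[Theorem~2.2]{BDPP13}; in any characteristic, \cite[Theorem~2.22]{FL17} and \cite{Das17}}]\label{thm:bdpp}
Let $Y$ be an integral projective variety over $\Bbbk$ and $Y_0\subsetneq Y$ a closed subset. If a $\mathbb Q$-Cartier divisor $D$ has nonnegative degree on every irreducible curve not contained in $Y_0$, then $D$ is pseudo-effective.
\end{theorem}

Suppose in addition that $Y$ maps onto a smooth curve, with fiber class $F$, and that $D$ is relatively ample. Then $D+cF$ is ample for large $c$, so $D+\eta F$ is big for every $\eta>0$. This link between heights and small sections is standard in Arakelov geometry; see~\cite{Bal21}. Part (i) of the next lemma is the absolute Minkowski theorem of Roy and Thunder~\cite{RT96}.

\begin{lemma}\label{lem:mink}
Let $\cE$ be a vector bundle.
\begin{enumerate}
\item[(i)] Over $\Omega$, it has a basis $(y_i)$ with $\sum_i\hgt(y_i)\le1-\deg\cE$.
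\item[(ii)] Every nonzero $y$ has a nonzero multiple $y'$ with $v(y')\ge0$ at finite places and $v(y')\ge-\hgt(y)-1$ above $\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), it suffices to span each step $W$ of the Harder--Narasimhan filtration by vectors of height at most $-\mu+\eta$, where $\mu$ is the least slope of $W$ and $\eta>0$ is small. In characteristic $p$, first pull $\cE$ back by a high power of Frobenius. This preserves the genus and increases $[K:\Bbbk(t)]$, so Riemann--Roch gives the vectors. In characteristic zero, $\operatorname{Sym}^NW^*$ has largest slope $-N\mu$. Hence, on the variety of lines in $W$, the class $\cO(1)+(\mu-\eta)F$ is not pseudo-effective, where $F$ is the pullback of a point of $\mathbb P^1$. Theorem~\ref{thm:bdpp} gives a Zariski-dense set of lines of height less than $-\mu+\eta$.

For (ii), the scalar must be a section of a $\mathbb Q$-divisor of positive degree. Some multiple of this divisor has a nonzero section, and we take a root of it.
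\end{proof}

\section{Main theorem and consequences}\label{sec:main}

We combine the existence of certificates (Corollary~\ref{cor:special}), their consequences (Theorems~\ref{thm:ineq} and~\ref{thm:decode}), and the maps of Lemma~\ref{lem:maps}. The terminology is defined in Section~\ref{sec:cert}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:design}]
Let $c=16$ for Theorem~\ref{thm:main} and $c=\operatorname{char}\K$ for Theorem~\ref{thm:design}. Put $\eta=\eps/(4c)$ and $d_0=\lceil2c/\eps\rceil$. We need list certificates for all $d\le d_0$. For Theorem~\ref{thm:design} we also need design certificates over $\K$ for all $d\le r$.

Corollary~\ref{cor:special} gives $m$ and a nonzero polynomial $\cH$ in $g=m^2$ variables such that $\cH(B)\ne0$ guarantees all these certificates. For Theorem~\ref{thm:main}, we apply it over $\mathbb Q$, and then over $\F_p$ for each of the finitely many $p$ modulo which $\cH$ vanishes. So $m$, $\deg\cH$ and the sizes of the certificates are bounded independently of $q$ and $n$.

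For large $C$, Lemma~\ref{lem:maps} gives a map $\pi$ of degree $h$, with $n\le gh\le cn$, and $\deg\cH+1$ split values. Some $g$-tuple $B$ of these values has $\cH(B)\ne0$, and we find one by exhaustive search. Put $\tilde A=\pi^{-1}(B)$ and let $A$ consist of any $n$ of its points. Then $2\eta|\tilde A|\le\eps n/2$.

\emph{Subspace design.} Apply Theorem~\ref{thm:ineq} to a basis of a $\K$-space of messages of dimension $d\le r$. The dimensions of its coordinate kernels sum to at most $dk+\eps n/2$.

\emph{List size.} Let $f_0,\dots,f_L$ be distinct messages with $L\le d_0$, and apply Theorem~\ref{thm:ineq} to $(f_i-f_0)_{i\ge1}$. Their total agreement with any word is at most $n+Lk+\eps n/2$. So their average distance from it is at least
\begin{equation}\label{eq:avg}
 \frac{L}{L+1}(1-R)-\frac{\eps}{2(L+1)} .
\end{equation}
This proves (a) for $L\le d_0$. The quantity \eqref{eq:avg} exceeds $1-R-\eps$ once $L\ge(1-R)/\eps$, which gives the list size in (b). For $L>d_0$, the average distance is at least that of the closest $d_0+1$ codewords. It is therefore greater than $(1-R-\eps)_+$, which completes (a).

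\emph{Decoding.} Extend the received word arbitrarily to $\tilde A$. Apply Theorem~\ref{thm:decode} with $d=d_0$ and $a=\lceil k+\eps n\rceil$, and keep the outputs that are close on $A$. The hypothesis holds because $(d_0+1)a>d_0k+2cn$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:line}]
Theorem~8.1 of~\cite{AGG26} and the proofs of its Corollaries~8.2 and~8.3 give these conclusions for any $\F_q$-linear code, with $q$ large, that has $\tau(r)\le R+\eps/4$ over some subfield for a suitable $r=2^{O(\eps^{-3})}$. Apply Theorem~\ref{thm:design} with $\K=\F_p$ and $\eps/4$.
\end{proof}

\section{Certified evaluation points}\label{sec:cert}

\subsection{Assumptions and the agreement bound}

Fix $d\ge1$. We treat two cases together. Each consists of a field $\kappa$, a finite set $\cL$ of nonzero linear forms on $\kappa^d$, and a monotone weight $e(\Lambda)\in\{0,\dots,d\}$ on flats. A \emph{flat} is the intersection of $\cL$ with a subspace of forms.
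\begin{itemize}
\item In the \emph{design case}, $\kappa$ is finite, $\cL$ contains all nonzero forms, and $e(\Lambda)=\dim\operatorname{span}\Lambda$.
\item In the \emph{list case}, $\kappa$ is finite or $\mathbb Q$, and $\cL=\{z_i-z_j:0\le j<i\le d\}$ with $z_0=0$. Flats correspond to partitions of $\{0,\dots,d\}$, and $e(\Lambda)+1$ is the size of a largest block.
\end{itemize}
Fix also $\eta>0$ and an integer $m$, and put $g=m^2$ and $\tau_0=\lfloor\eta mg\rfloor$. Let $u=(u_0,\dots,u_{m-1})$, where each $u_j$ is a vector of $d$ variables. Define
\[
 \ell_{\lambda,b}=\sum_{j<m}(b-t)^j\lambda(u_j),\qquad
 \mathfrak i_{\Lambda,b}=\bigl((t-b)^m,\ \ell_{\lambda,b}:\lambda\in\Lambda\bigr),\qquad
 \Pi=\prod_{\lambda\in\cL}\lambda(u_0).
\]

\begin{definition}[Certificates]
Let $B$ be a $g$-tuple of distinct elements of a field $E$, which contains $\kappa$ in the design case. A form $Q\in E(t)[u]$ of degree $Ndm$, with $N\ge1$, is \emph{admissible modulo} a homogeneous ideal $\fJ$ if it is congruent modulo $\fJ$ to two forms of the same degree:
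\begin{enumerate}
\item[(i)] a form $Q'\in E[t][u]$ that lies in $\mathfrak i_{\Lambda,b}^{Ne(\Lambda)}$ for every flat $\Lambda$ and every $b\in B$;
\item[(ii)] a form $Q''$ whose coefficients are rational functions with poles of order at most $N\tau_0$ at $t=\infty$.
\end{enumerate}
We call $N$ its \emph{level}. A \emph{certificate} for $B$ is a finite sequence $Q_1,Q_2,\dots$, each admissible modulo the ideal of its predecessors, that generates an ideal containing a power of $\Pi$.
\end{definition}

A value $b\in\F_q$ is \emph{split} for a rational function $\pi\in\F_q(X)$ of degree $h$ if it has $h$ distinct preimages in $\F_q$. We call $A=\pi^{-1}(B)$ \emph{certified} if $B$ consists of split values, $B$ has a certificate, and $m\ge4d/\eta$. Then $|A|=gh$.

\begin{theorem}[Agreement bound]\label{thm:ineq}
Let $A$ be certified, and let $f\in\F_q[X]_{<k}^d$ satisfy $\lambda(f)\ne0$ for all $\lambda\in\cL$. Put $\Lambda_\alpha=\{\lambda\in\cL:\lambda(f)(\alpha)=0\}$. Then
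\[
 \sum_{\alpha\in A}e(\Lambda_\alpha)\le dk+2\eta|A| .
\]
\end{theorem}

\subsection{Proof of the agreement bound}

Put $t=\pi(X)$. Since $b\in B$ is split, $\pi$ is separable and $t-b$ is a uniformizer at each $\alpha$ above $b$. Write $f^{[j]}$ for the Hasse derivatives with respect to $t$. Write $\pi=\pi_1/\pi_2$ in lowest terms, and put $w=\pi_1'\pi_2-\pi_1\pi_2'$ and $k'=k+4mh$. Our parameters give
\begin{equation}\label{eq:slack}
 dk'+\tau_0h/m\le dk+2\eta|A| .
\end{equation}

\begin{lemma}\label{lem:jets}
For $f\in\F_q[X]_{<k}$ and $j<m$, the function $u_j(f)=w^{2m}f^{[j]}$ is a polynomial of degree at most $k'$. At each $\alpha\in A$ above $b$,
\[
 \sum_{j<m}(b-t)^ju_j(f)\equiv w^{2m}f(\alpha)\pmod{(t-b)^m}.
\]
\end{lemma}
\begin{proof}
Let $\sigma=\sum_{j\ge1}\sigma_j\xi^j$ solve $\pi(X+\sigma)=\pi(X)+\xi$, so that $f(X+\sigma)=\sum_jf^{[j]}\xi^j$. After clearing denominators, the equation reads $w\sigma+\sum_{i\ge2}p_i\sigma^i=\xi\sum_{i\ge0}\tilde p_i\sigma^i$, where $w,p_i,\tilde p_i$ are polynomials of degree at most $2h$. By induction, $w^{2j-1}\sigma_j$ is a polynomial of degree at most $2h(2j-1)$. This gives the first claim. For the second, expand $f$ in powers of $T=t-b$ and use
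\begin{equation}\label{eq:taylor}
 \sum_{j<m}(-T)^j(T^i)^{[j]}=T^i\sum_{j<m}(-1)^j\binom ij=0\qquad(0<i<m).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Suppose the bound fails. We show by induction that each form $Q$ of the certificate vanishes at $u(f)$. This contradicts $\Pi(u(f))\ne0$.

The predecessors of $Q$ vanish, so $Q,Q',Q''$ have a common value $y\in\F_q(X)$. Use $Q'$ where $t$ is finite and $Q''$ where it is infinite. This shows that $y$ has at most $Ndmk'+N\tau_0h$ poles. By Lemma~\ref{lem:jets}, $y$ vanishes to order at least $Nm\,e(\Lambda_\alpha)$ at each $\alpha$. By \eqref{eq:slack} it has more zeros than poles, so $y=0$.
\end{proof}

\section{Efficient list decoding}\label{sec:decode}

\begin{theorem}\label{thm:decode}
Let $A$ be certified in the list case, and let $k\le|A|$ and $a\le|A|$ be integers with $(d+1)a>dk+(1+2\eta)|A|$. Given $\pi$, $B$ and $y\in\F_q^A$, one can deterministically find all $f\in\F_q[X]_{<k}$ with at least $a$ agreements with $y$. The time is $O(1)\poly(|A|,p,\log q)$, where the constant depends only on $d$, $m$ and the size of the certificate.
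\end{theorem}

\paragraph{The algorithm.}
Let $K=\F_q(X)$ and let $U=(U_0,\dots,U_{m-1})$ be scalar variables. For $\alpha\in A$ above $b$, put
\[
 E_\alpha=\sum_{j<m}(b-t)^jU_j-w^{2m}y_\alpha .
\]
For a level $N$, let $\mathcal P_N$ be the vector bundle on the $X$-line whose generic fiber is $K[U]_{\le Ndm}$ and whose lattices have the following bases:
\begin{itemize}
\item at $\alpha\in A$, the elements $(t-b)^{m(N-c_0)_+}E_\alpha^{c_0}U_1^{c_1}\cdots U_{m-1}^{c_{m-1}}$;
\item at $X=\infty$, the monomials in the $U_j/X^{k'}$;
\item elsewhere, the monomials in the $U_j$.
\end{itemize}
Start with the ideal $\fI_0=0$ of $K[U]$, and run one round for each form $Q_i$ of the certificate. In round $i$, let $N$ be the level of $Q_i$, and let $\cE$ be the quotient of $\mathcal P_N$ by the subspace $\fI_{i-1}\cap K[U]_{\le Ndm}$. Split $\cE$ into line bundles and write $\cE=\cE^+\oplus\cE^-$, where $\cE^+$ collects those of degree greater than $-Nma$. Let $\fI_i$ be generated by $\fI_{i-1}$ and the preimage of $\cE^+$.

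After the last round, find a nonzero polynomial in $U_0$ alone in the ideal. Divide its roots in $K$ by $w^{2m}$ and test each of them.

\begin{proof}[Proof of Theorem~\ref{thm:decode}]
\emph{No message is lost.} Let $f$ have at least $a$ agreements, and suppose that $\fI_{i-1}$ vanishes at $u(f)$. By Lemma~\ref{lem:jets}, evaluation at $u(f)$ maps $\cE$ to a line bundle of degree at most $-Nma$. It therefore kills $\cE^+$, so $\fI_i$ vanishes at $u(f)$.

\emph{The last step succeeds.} Take $d+1$ copies $U^{(0)},\dots,U^{(d)}$ of the variables, and substitute $u=(U^{(l)}-U^{(0)})_{l=1}^d$ in the certificate. We claim that $Q_i$ becomes zero in $(K[U]/\fI_i)^{\otimes(d+1)}$, the tensor product being over $K$.

By induction, $Q_i,Q_i',Q_i''$ have the same image in $(K[U]/\fI_{i-1})^{\otimes(d+1)}$. This image is a rational section $\bar Q$ of $\cE^{\otimes(d+1)}$, and we bound its poles.

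At $\alpha\in A$, expand $Q_i'$ in the variables $E_\alpha^{(l)}$ and $U_j^{(l)}$ with $j\ge1$. Consider a monomial with exponent $c_l$ on $E_\alpha^{(l)}$, and let $I=\{l:c_l<N\}$. If $I$ is nonempty, condition (i) for the partition with block $I$ and singletons gives
\[
 Q_i'\in\bigl((t-b)^m,\ E_\alpha^{(l)}:l\in I\bigr)^{N(|I|-1)} .
\]
So the coefficient of this monomial has order at least $m\sum_l(N-c_l)_+-Nm$. Hence $\bar Q$ has a pole of order at most $Nm$ at $\alpha$.

The lattice at $X=\infty$ contributes at most $Ndmk'$ further poles, and by (ii) the points above $t=\infty$ contribute at most $N\tau_0h$. By \eqref{eq:slack}, the total is less than $(d+1)Nma$. Every summand of $(\cE^-)^{\otimes(d+1)}$ has degree at most $-(d+1)Nma$, so the component of $\bar Q$ there is zero. All other components involve $\cE^+$, which proves the claim.

Thus, for the final ideal $\fI$ and the exponent $\nu$ given by the certificate, the nonzero polynomial $\prod_{l<l'}(U_0^{(l')}-U_0^{(l)})^\nu$ is zero in $(K[U]/\fI)^{\otimes(d+1)}$. So $1,U_0,\dots,U_0^{d\nu}$ are linearly dependent modulo $\fI$. The resulting polynomial has $w^{2m}f$ as a root for every required $f$.

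\emph{Running time.} The number of rounds and all degrees in $U$ are constant. By Hermann's degree bound for ideal membership~\cite{Her26}, a bounded-degree part of $\fI_i$ is computed by linear algebra of constant size over $K$. Chinese remaindering gives an $\F_q[X]$-basis of $\mathcal P_N$ with coefficients of degree $O(|A|)$. The bundle $\cE^+$ is the common kernel of all maps $\cE\to\cO(-Nma)$. Such a map is given by its values on this basis, which are polynomials of degree $O(|A|)$ subject to $\F_q$-linear conditions. So Gaussian elimination finds these maps. By Cramer's rule, each round increases degrees in $X$ by at most a constant factor. The final roots are found by deterministic bivariate factorization in time $\poly(|A|,p,\log q)$~\cite{GK85}.
\end{proof}

\section{Existence of certificates}\label{sec:exist}

From now on $B=(b_1,\dots,b_g)$ consists of indeterminates over $\kappa$, and $\Bbbk=\overline{\kappa(B)}$. For a nonzero $u\in\Omega^{dm}$ and a place $v\mid b$ with $b\in B$, define the flat
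\[
 \Lambda_v(u)=\{\lambda\in\cL: v(\ell_{\lambda,b}(u))\ge v(u)+\sqrt m\}.
\]
The next theorem is an analogue of Theorem~\ref{thm:ineq} in which the $u_j$ need not be derivatives and may live on a curve of any genus.

\begin{theorem}[Height inequality]\label{thm:height}
Fix either case, $d$ and $\eta>0$. For all sufficiently large $m$, every $u\in\Omega^{dm}$ with $\Pi(u)\ne0$ satisfies
\[
 \int_{v\mid B}e(\Lambda_v(u))\le d\hgt(u)+\eta g .
\]
\end{theorem}

We prove it in Section~\ref{sec:height}. First we use it to obtain certificates.

\begin{theorem}\label{thm:exist}
For all sufficiently large $m$, the tuple $B$ has a certificate over $\kappa(B)$.
\end{theorem}
\begin{proof}
Start with $\fJ=0$, and keep adjoining forms that are admissible modulo $\fJ$ and do not lie in it. The process stops because $\kappa(B)(t)[u]$ is Noetherian. Extend scalars to $\Bbbk$. The final ideal $\fJ$ still contains every form admissible modulo $\fJ$, since the components of such a form in a basis of $\Bbbk/\kappa(B)$ are admissible. It suffices to show $\Pi\in\sqrt\fJ$. Suppose instead that a minimal prime $\mathfrak q$ of $\fJ$ avoids $\Pi$.

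\emph{A form that is admissible modulo $\mathfrak q$.} For $b\in B$, let $\mathfrak a_b$ be the ideal generated by
\[
 (t-b)^{me(\Lambda)}\prod_{\lambda\in\cL\setminus\Lambda}\ell_{\lambda,b}^{\,d},\qquad\Lambda\text{ a flat}.
\]
Then $\mathfrak a_b\subseteq\mathfrak i_{\Lambda',b}^{e(\Lambda')}$ for every flat $\Lambda'$. Indeed, the power of $t-b$ suffices if $\Lambda'\subseteq\Lambda$, and otherwise one of the other factors does. For $m\ge|\cL|$ the generators have degree at most $dm$ in $u$.

Let $\cM$ be the bundle of forms of degree $dm$ on the $t$-line with the following lattices. At $b\in B$, the form lies locally in $\mathfrak a_b$. At $\infty$, its coefficients have poles of order at most $\tau_0$. Elsewhere they are regular. Embed the variety of $\mathfrak q$ in the generic fiber of $\mathbb P(\cM)$ by the Veronese map, and let $Y$ be its closure. The class $\cO(1)$ is relatively ample on $Y$.

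A horizontal curve in $Y$ corresponds to a point $u\in\Omega^{dm}$, up to scaling. The normalized degree of $\cO(1)$ on it is $-\int\min_Q v(Q(u))$, where $Q$ ranges over the lattice at $v$. At $v\mid b$, the generator for $\Lambda_v(u)$ bounds this minimum by $dm\,v(u)+me(\Lambda_v(u))+d|\cL|\sqrt m$. If $\Pi(u)\ne0$, Theorem~\ref{thm:height} with $\eta/2$ shows that the degree is at least
\[
 \tau_0-\eta mg/2-d|\cL|g\sqrt m\ge2
\]
for large $m$. By Theorem~\ref{thm:bdpp} and the remark after it, $\cO(1)-F$ is big. For large $N$, the direct image of $\cO_Y(N)$ is the image of $\operatorname{Sym}^N\cM$ modulo $\mathfrak q$. So for some $N$, this image has a nonzero global section vanishing at $\infty$. Lift the section over the affine line, and separately at $\infty$. We obtain a form $Q\notin\mathfrak q$ that is admissible modulo $\mathfrak q$, with pole order at most $N\tau_0-1$ in (ii).

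\emph{Returning to $\fJ$.} As $\mathfrak q$ is an associated prime, $\mathfrak q=(\fJ:G)$ for some form $G$. Multiply $G$ by a power of a variable outside $\mathfrak q$ and by a nonzero polynomial in $t$, so that it satisfies (i) at some level. We have $G\mathfrak q\subseteq\fJ$, and each factor $Q$ saves one in (ii). Hence $GQ^c$ is admissible modulo $\fJ$ for large $c$. It does not lie in $\fJ$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:special}
For all sufficiently large $m$ there is a nonzero polynomial $\cH\in\kappa[B]$, with integer coefficients if $\kappa=\mathbb Q$, with the following property. Let $\F_q$ be a finite field, containing $\kappa$ if $\kappa$ is finite. Every tuple over $\F_q$ at which $\cH$ is nonzero has a certificate. Its length, its levels and its exponent of $\Pi$ do not depend on $q$ or on the tuple.
\end{corollary}
\begin{proof}
A certificate, together with the forms $Q',Q''$ and the cofactors for all ideal memberships, is a finite list of identities. Write each rational function of $t$ with a monic denominator. Let $\cH$ be a common denominator of all coefficients in $\kappa(B)$, multiplied by $\prod_{i<j}(b_i-b_j)$. Where $\cH\ne0$, the identities specialize and the bounds on poles are preserved.
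\end{proof}

Since these identities can be checked, $m$ and $\cH$ can be found by a search that does not depend on $n$ or $q$.

\section{Proof of the height inequality}\label{sec:height}

Suppose Theorem~\ref{thm:height} fails for infinitely many $m$, and fix a counterexample $u$ for each. Since $e\le d$, it has $\hgt(u)<g$. We pass to a limit in which the series $\sum_ju_j\xi^j$ behaves like a vector of polynomials with honest derivatives.

\subsection{The limit field}

Introduce a precision $M$, ranging over the factorials. Fix nonprincipal ultrafilters on the values of $M$ and on the bad values of $m$. All limits, ultraproducts and $o(\cdot)$ terms refer to the iterated limit $\lim_M\lim_m$. Thus $M\to\infty$, while $M\le\sqrt m$ and $M=o(g)$.

In the ultraproduct of the rings $\Omega[[\xi]]$, the sequences with $\lim\ord_\xi/M>0$ form a prime ideal. Let $\cK$ be the fraction field of the quotient. The Hasse derivatives $y\mapsto y^{[j]}$ in $\xi$ preserve the ideal, so they act on $\cK$. Put $s=t+\xi$. For real $\theta$, let $\bS_\theta\subseteq\cK$ consist of the elements represented by series whose coefficients are integral over $\Bbbk[t]$ and have degree at most $(\theta+o(1))g$.

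The places above $B$, with their measure divided by $g$, form a probability space. From now on $v$ ranges over the ultraproduct of these spaces, with its Loeb measure~\cite{Loe75}. Let $v\mid b$, and let $D_v$ be the ultraproduct of the valuation rings of $v$ modulo the prime ideal $\{c:\lim v(c)/M>0\}$. Given a series with $v$-integral coefficients, truncate it modulo $\xi^M$ and substitute $\xi=T-(t-b)$. Since $v(t-b)=1$, this defines a homomorphism from a subring of $\cK$ to $D_v[[T]]$. It sends $s-b$ to $T$ and commutes with Hasse derivatives.

We extend this \emph{expansion at $v$} to fractions whose denominator has nonzero image, and write $\ord_v$ for its $T$-adic order. The order of a vector or matrix is the least order of its entries, and \emph{integral} means of nonnegative order.

\begin{lemma}\label{lem:product}
Every nonzero $y\in\bS_\theta$ satisfies $\int\ord_vy\le\theta$.
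\end{lemma}
\begin{proof}
Represent $y$ as $\xi^{j}y'$ with $j=o(M)$ and $y'(0)\ne0$. The constant term $(b-t)^j$ in the expansion of $\xi^j$ is nonzero in $D_v$, so $\ord_vy=\ord_vy'$. If this order is at least $i$, then setting $T=t-b$ in the truncated series gives $v(y'(0))\ge i$. The product formula for $y'(0)$ bounds $\int\min(i,\ord_vy)$ by $\theta$ for every $i$.
\end{proof}

Call $y$ \emph{exact of degree $\theta$} if equality holds in the lemma. For example, $Z=\prod_{b\in B}(s-b)$ is exact of degree one and has order one everywhere. Let $\bL_\theta$ consist of the fractions $y/y'$ with $y'$ exact of some degree $\theta'$ and $y\in\bS_{\theta+\theta'}$. The $\bL_\theta$ are increasing additive groups, stable under derivatives, and $\bL_\theta\bL_{\theta'}\subseteq\bL_{\theta+\theta'}$. Lemma~\ref{lem:product} holds for them. If equality holds for $y\in\bL_\theta$, then $1/y\in\bL_{-\theta}$.

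A \emph{pattern} assigns to each place above $B$ a space $\Lambda_v$ of linear forms on $\kappa^d$, taken from a fixed finite family. The assignment may depend on $m$ but not on $M$, and it depends only on the restriction of $v$ to a finite extension of $\Bbbk(t)$. A vector $f\in\bS_\theta^d$ \emph{satisfies} the pattern if $\ord_v\lambda(f)\ge1$ for all $v$ and $\lambda\in\Lambda_v$. Our goal is a subspace-design bound in the limit.

\begin{proposition}\label{prop:limit}
If $f\in\bS_\theta^d$ has $\kappa$-linearly independent coordinates and satisfies a pattern, then $\int\dim\Lambda_v\le d\theta$.
\end{proposition}

\subsection{Reduced bases}

The following lemma replaces the reduced basis of a polynomial module.

\begin{lemma}\label{lem:basis}
For every pattern there is a basis $G_1,\dots,G_d$ of $\cK^d$ whose vectors satisfy the pattern, with $G_a\in\bS_{\theta_a}^d$, $\theta_1\le\dots\le\theta_d$, and $\sum_a\theta_a=\int\dim\Lambda_v$.
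\end{lemma}
\begin{proof}
Let $J_N$ be the bundle with generic fiber $(\Omega[\xi]/\xi^N)^d$ and the following lattices. At $v\mid b\in B$, the vector is integral and, for each $\lambda\in\Lambda_v$, its image under $\lambda$ is $s-b$ times an integral element. Elsewhere the vector is integral. There are exact sequences $0\to J_{N'}\to J_{N+N'}\to J_N\to0$, the first map being multiplication by $\xi^N$.

For a subspace $W$ of $J_N$ and real $x$, call $(g^{-1}\deg W+x\dim W)/N$ its \emph{score}. Let $\phi_N(x)$ be the limit in $m$ of the supremum of the scores. The exact sequences make $N\phi_N(x)$ subadditive in $N$, so $\phi_N$ converges pointwise to a convex function $\phi$. The bundle $J_N$ lies in the trivial bundle and is spanned by the vectors $Z\xi^je_a$, which have height at most $g$. Hence
\begin{equation}\label{eq:ends}
 \phi(x)=0\quad(x\le0),\qquad \phi(x)=dx-\int\dim\Lambda_v\quad(x\ge1).
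\end{equation}

Let $\phi$ be differentiable at $x$, with $\phi'(x)=r$. We show that $r$ is an integer and that $r$ independent vectors in $\bS_x^d$ satisfy the pattern.

Take a basis $(y_i)$ of $J_M$ from Lemma~\ref{lem:mink}(i). Let $W$ be the $\Omega[\xi]$-module generated by the $y_i$ of height at most $xg$. The lines through the $y_i$ span a subsheaf of colength at most one. So every subspace $W'$ satisfies
\[
 \deg W'+xg\dim W'\le1+\sum_i(xg-\hgt y_i)_+ .
\]
For $W'=W$ the left side is at least the sum on the right. Indeed, this holds for the span of the chosen $y_i$, multiplication by $\xi$ does not increase heights, and adjoining a vector of height at most $xg$ does not lower the score. Therefore $W$ has score $\phi(x)-o(1)$.

Fix a small $\zeta>0$. Choose $\delta>0$ with $\phi(x\pm\delta)\le\phi(x)\pm r\delta+\zeta\delta$. Then choose $N$ with $|\phi_N-\phi|<\zeta^2\delta$ at $x$ and at $x\pm\delta$. Comparing scores at these three points shows that a subspace of $J_N$ with score at least $\phi(x)-\zeta\delta$ has dimension within $3\zeta N$ of $rN$.

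Filtering $W$ by powers of $\xi^N$ gives $M/N$ subspaces $W_0,W_1,\dots$ of $J_N$. Their scores are at most $\phi(x)+\zeta^2\delta$, and their average score is at least that of $W$. So all but a $2\zeta$ fraction of them have dimension within $3\zeta N$ of $rN$. Let $\nu_1\le\dots\le\nu_d\le M$ be the exponents in the Smith form of $W$. Then $\dim W_i=N\cdot|\{a:\nu_a\le iN\}|$ for all but $d$ values of $i$. As $\zeta$ is arbitrary, $r$ is an integer and $\nu_a=o(M)$ for $a\le r$. Some $r\times r$ minor of the generators of $W$ thus has $\xi$-order $o(M)$. After scaling by Lemma~\ref{lem:mink}(ii), the corresponding generators are the required vectors.

By \eqref{eq:ends}, it follows that $\phi(x)=\sum_a(x-\theta_a)_+$ with $\sum_a\theta_a=\int\dim\Lambda_v$. Letting $x$ decrease to $\theta_a$ slowly enough along the ultrafilter gives $a$ independent vectors in $\bS_{\theta_a}^d$ that satisfy the pattern. Choose the basis greedily.
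\end{proof}

\subsection{A degree gap excludes unexpected zeros}

\begin{lemma}\label{lem:rigid}
Let $G\in\mathrm{GL}_d(\cK)$ have columns $G_a\in\bL_{\theta_a}^d$, where $\theta_1<\theta_2\le\dots\le\theta_d$. Suppose the places are divided into finitely many measurable classes, each with a matrix
\[
 P(T)=P_0\diag(T^{c_1},\dots,T^{c_d}),\qquad P_0\in\mathrm{GL}_d(\kappa),\quad c_a\in\mathbb Z,
\]
such that $P^{-1}G$ is integral almost everywhere and $\sum_a\theta_a=\int\sum_ac_a$. Then every $\kappa$-linear form $\lambda$ with $\lambda(G_1)\ne0$ satisfies $\ord_v\lambda(G_1)=\ord_vG_1$ almost everywhere.
\end{lemma}

\begin{proof}
We discard null sets of places as needed. Lemma~\ref{lem:product} forces $\ord_v\det G=\sum_ac_a$, with equality in the lemma. So $G^{-1}P$ is integral, and row $a$ of $G^{-1}$ has entries in $\bL_{-\theta_a}$. In particular, $\ord_vG_1$ takes finitely many values.

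Suppose the conclusion fails for $\phi=\lambda(G_1)\neq0$. Multiply $G$ by a power of $Z$, shifting the $c_a$ and $\theta_a$ accordingly. We may then assume that
\[
 \ord_vG_1=0\quad\text{and}\quad\ord_v\phi\ge1\qquad\text{on a set $\Sigma$ of measure }\sigma>0 .
\]
Choose a form $\lambda_0$ with constant coefficients such that $y_0=\lambda_0(G_1)$ has order $\ord_vG_1$ almost everywhere. One of the forms $\sum_ac^{a-1}z_a$, with $c$ in the ultraproduct of the fields $\Bbbk$, will do. There are uncountably many of them, and at most $d-1$ fail at any one place.

\paragraph{The algebra.}
The \emph{base variables} are $Z$, the entries of $G$ and $G^{-1}$, and $\zeta_a=\lambda_0(G_a)/y_0$ for $a\ge2$. There is an integer $C_0$ such that they and $y_0$ have order at least $-C_0$, and such that $y_0$ and its products with the base variables lie in $\bL_{C_0}$. For an integer $m_0$ to be chosen later, the \emph{jet variables} are the coordinates of
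\[
 x_j=G^{-1}G_1^{[j]}\quad(0\le j<m_0),\qquad\text{so that}\quad x_{a,j}\in\bL_{\theta_1-\theta_a}.
\]
Give the base variables weight $1$, give $x_{1,j}$ weight $5j+3$, and give $x_{a,j}$ weight $5j+1$ for $a\ge2$. For a monomial $\fm$, let $\beta(\fm)$ be its degree in the base variables and $\nu(\fm)$ its degree in the $x_{a,j}$ with $a\ge2$.

Let $F\subseteq\cK$ be the ultraproduct of the fields $\kappa(s)$. Its nonzero elements have order zero at every $v$, because each $b$ is transcendental over $\kappa$. Let $V_w\subseteq\cK$ be the $F$-span of the monomials of weight at most $w$. The variables generate a domain over $F$, of dimension $z$ say, and $N(w)=\dim V_w$ is asymptotic to a positive multiple of $w^z$.

Fix a monomial order refining the weight. A monomial is \emph{standard} if it is not an $F$-combination of smaller ones. Divisors of standard monomials are standard, and those of weight at most $w$ form a basis of $V_w$. Let $W$ be large in terms of all other parameters, and put $N=N(W)$ and $\rho=W/(z+1)$. Below, $\fm$ ranges over the standard monomials of weight at most $W$, and \emph{implied constants depend on neither $m_0$ nor $W$}.

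We have $\sum_{w<W}N(w)\le2\rho N$. Also, at most $N(W-i)$ of the $\fm$ are divisible by the $i$-th power of a given base variable. Hence, for each fixed $x\ge0$,
\begin{equation}\label{eq:hilbert}
 \sum_\fm(W-\wt\fm)\le2\rho N,\qquad\sum_\fm\beta(\fm)=O(\rho N),\qquad N(W+x\rho)\le2e^xN .
\end{equation}
Elements of $V_W[T,T^{-1}]$ have expansions at each $v$, with $T$ read as the local variable.

\paragraph{Interpolation.}
Put $\gamma=\theta_2-\theta_1>0$. Let $\cN\subseteq V_W[T]$ be an $F[T]$-submodule containing $T^iV_W[T]$ for some $i$. Suppose its elements have order at least $\omega(v)$ at $v$, for a simple function $\omega$. Let $S$ be a nonempty set of monomials $\fm$ with $\beta(\fm)\le\beta$ and $\nu(\fm)\ge\nu$, for integers $\beta,\nu\ge0$. We claim that
\begin{equation}\label{eq:siegel}
 \int\omega\le\frac{\codim_F\cN}{|S|}+2C_0\beta-\gamma\nu .
\end{equation}

Represent the numerator and denominator of each variable by a polynomial in $\xi$ of degree less than $M$. Their coefficients generate a field $K_1$ over $\kappa(t)$ of transcendence degree $O_{m_0}(M)=o(g)$. So some $B'\subseteq B$ of size $(1-o(1))g$ is algebraically independent over $K_1$. The standard monomials remain independent over the ultraproduct of the fields $\kappa(B')(s)$. Indeed, clear denominators in a relation and expand it in monomials in $B'$. The $\xi$-order of the sum is the least $\xi$-order of a component, so a nonzero component gives a relation over $F$.

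Write finitely many generators of $\cN$ in the standard basis. At almost every index $(M,m)$ they define a submodule of $\kappa(s)[T]^N$ with the same Smith form. For $b\in B'$, let $\cO_b$ be the local ring of $\kappa(B')(s)$ at $s=b$; it contains $\kappa(s)$. Substituting $T=s-b$ gives a submodule of $\cO_b^N$ of colength $\codim\cN$. Put $\Delta=\codim\cN/|S|$. Counting equations over $\kappa(B')$ gives a nontrivial combination
\[
 Q=\sum_{\fm\in S}a_\fm(s)\,\fm,\qquad\deg a_\fm\le\Delta g,
\]
whose coefficient vector lies in all these submodules. Then $Q\ne0$ in $\cK$, and $\ord_vQ\ge\omega(v)$ almost everywhere. Moreover, $y_0^\beta Q\in\bL_{\Delta+C_0\beta-\gamma\nu}$. Lemma~\ref{lem:product} now gives \eqref{eq:siegel}.

\paragraph{Step 1: integrality is cheap.}
Let $\cN_0\subseteq V_W[T]$ consist of the elements that are integral at all remaining places. We show that $\codim\cN_0=O(\rho N)$.

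Fix a class of places. We have $P\,(P^{-1})^{[i]}=T^{-i}A_i$, where $A_i$ is a matrix over $\kappa$ and $A_0=I$. The vectors
\[
 x_j'=G^{-1}P\,(P^{-1}G_1)^{[j]}=x_j+\sum_{i=1}^jT^{-i}\,G^{-1}A_iG\,x_{j-i}
\]
are integral on this class. The coefficient of $T^{-i}$ has weight at most $5(j-i)+5\le5j+1-i$. Let $\fm'$ be obtained from $\fm$ by replacing $x$ with $x'$. Then $\fm'-\fm\in\sum_{i\ge1}T^{-i}V_{\wt\fm-i}$. By triangularity, the elements $T^{\wt\fm-W}\fm'$ form an $F[T]$-basis of
\[
 \tilde V=\sum_{w\le W}T^{w-W}V_w[T]\supseteq V_W[T].
\]
The elements $T^{C_0\beta(\fm)}\fm'$ are integral on the class. They span a submodule of $\tilde V$ of codimension $\sum_\fm(W-\wt\fm+C_0\beta(\fm))$, which is $O(\rho N)$ by \eqref{eq:hilbert}. Intersecting these submodules with $V_W[T]$, over all classes, proves the bound. It also shows that $\cN_0$ contains $T^iV_W[T]$ for some $i$.

\paragraph{Step 2: most monomials are light.}
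By \eqref{eq:hilbert}, there is $\beta=O(\rho)$ such that at most $\sigma N/16$ monomials have $\beta(\fm)>\beta$. Apply \eqref{eq:siegel} with $\cN_0$ and $\omega=0$. If at least $\sigma N/16$ of the other monomials have $\nu(\fm)\ge\nu$, we get $\gamma\nu=O(\rho)$. So there is an integer $\nu_0=O(\rho)$ such that all but $\sigma N/8$ monomials satisfy $\beta(\fm)+\nu(\fm)\le\nu_0$. Call these \emph{light} and the others \emph{heavy}.

\paragraph{Step 3: hidden derivatives give extra vanishing.}
Let $I_w\subseteq V_w$ consist of the elements integral on $\Sigma$. Their union $I$ is a domain. The element
\[
 x_{1,j}^\circ=x_{1,j}+\sum_{a\ge2}\zeta_ax_{a,j}=\lambda_0(G_1^{[j]})/y_0
\]
is integral on $\Sigma$, and it differs from $x_{1,j}$ by terms of lower weight. Replacing $x_{1,j}$ by $x^\circ_{1,j}$ in the $\fm$ therefore gives another basis $\{\fm^\circ\}$ of $V_W$. On $\Sigma$, each $x_{a,j}$ has order at least $-C_0$. So, with $\nu_1=C_0\nu_0$ and $W_1=W+\nu_1$, we have $Z^{\nu_1}\fm^\circ\in I_{W_1}$ for every light $\fm$.

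Put $\ell=\sum_{j<m_0}(-T)^j\phi^{[j]}$. By \eqref{eq:taylor}, it has order at least $m_0$ on $\Sigma$. Also $\phi^{[j]}=\lambda(Gx_j)\in I_{5j+5}$. For a constant $x$, let $\mu=\lceil x\rho\rceil$ and $c=\lceil\mu/m_0\rceil$, and define
\[
 \cM(w)=\bigoplus_{i<\mu}T^iI_{w+5i}\subseteq I[T]/T^\mu .
\]
Multiplication by $\ell$ maps $\cM(w-5)$ into $\cM(w)$. It is injective because $\phi\ne0$. The difference $\dim\cM(w)-\dim\cM(w-5)$ telescopes and is at most $N(w+5\mu)$. Hence $\ell^c\cM(W_1-5c)$ has codimension at most $cN(W_1+5\mu)$ in $\cM(W_1)$.

Split each $Y\in V_W[T]$ as $Y_{\rm light}+Y_{\rm heavy}$ in the basis $\{\fm^\circ\}$. Let $\cN$ be defined by
\[
 Y\in\cN_0,\qquad Y_{\rm heavy}\in T^\mu\cN_0,\qquad Z^{\nu_1}Y_{\rm light}\bmod T^\mu\ \in\ \ell^c\cM(W_1-5c).
\]
Its elements are integral everywhere and have order at least $\mu-\nu_1$ on $\Sigma$. Its codimension is at most
\[
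 2\codim\cN_0+\sigma\mu N/8+cN(W_1+5\mu).
\]
Apply \eqref{eq:siegel} with $S$ the set of light monomials, so that $|S|\ge N/2$, and with $\beta=\nu_0$ and $\nu=0$. Dividing by $\rho$ and using \eqref{eq:hilbert}, we obtain
\[
 \sigma x\le\sigma x/4+O(1)+O(xe^{5x}/m_0).
\]
This is false if we choose first $x$, then $m_0$, and then $W$ large enough.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
For a subspace $U\subseteq\overline\cK^{\,d}$, put $\psi(U)=\theta\dim U-\int\rank(\Lambda_v|_U)$. This function is supermodular and takes finitely many values, so it has a unique largest maximizer $U^*$. The space $U^*$ is invariant under $\operatorname{Aut}(\overline\cK/\kappa)$. As $\kappa$ is perfect, it is defined over $\kappa$. If $U^*$ is the whole space, then $\psi(U^*)\ge\psi(0)=0$, which is the claim.

Otherwise pass to the quotient by $U^*$, keeping the forms in $\Lambda_v$ that vanish on $U^*$. The image of $f$ is nonzero, since its coordinates are independent. The new function is $\psi(U)-\psi(U^*)$ for $U\supseteq U^*$. So it suffices to derive a contradiction from $f\ne0$ and the assumption that $\psi(U)<0$ for every $U\ne0$.

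Take the basis $G$ of Lemma~\ref{lem:basis}. Replacing a suitable column $G_a$ by $f$ gives a nonzero determinant of order at least $\dim\Lambda_v$ at each $v$. Lemma~\ref{lem:product} gives $\theta_a\le\theta$, and so $\theta_1\le\theta$. Let $r$ be the multiplicity of $\theta_1$, and let $U$ be the span of $G_1,\dots,G_r$. If $r=d$, then $\psi(U)=d\theta-d\theta_1\ge0$, a contradiction.

Suppose $r<d$. In a basis adapted to $\Lambda_v$, let $P=\diag(T,\dots,T,1,\dots,1)$, with $\dim\Lambda_v$ entries equal to $T$. Then $\bigwedge^rG$ and $\bigwedge^rP$ satisfy the hypotheses of Lemma~\ref{lem:rigid}, with first column $\Phi=G_1\wedge\dots\wedge G_r\in\bS_{r\theta_1}^{\binom dr}$. Let $r_v=\rank(\Lambda_v|_U)$. Choose $r_v$ forms in $\Lambda_v$ that are independent on $U$, and extend them by coordinate forms to a basis of the dual of $U$. The resulting minor is a nonzero $\kappa$-linear form in $\Phi$, and it has order at least $r_v$ at $v$. Finitely many such forms suffice for all $v$. By Lemma~\ref{lem:rigid}, $\ord_v\Phi\ge r_v$ almost everywhere. Lemma~\ref{lem:product}, applied to a nonzero coordinate of $\Phi$, gives $\int r_v\le r\theta_1\le r\theta$. Thus $\psi(U)\ge0$, again a contradiction.
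\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Scale the counterexamples by Lemma~\ref{lem:mink}(ii), and put $\theta=\lim\hgt(u)/g$. Then $f=\sum_ju_j\xi^j$ lies in $\bS_\theta^d$. For every $\lambda\in\cL$ we have $\lambda(f)\ne0$, because $\lambda(u_0)\ne0$. The constant term in the expansion of $\lambda(f)$ at $v\mid b$ is the class of $\ell_{\lambda,b}(u)$. It is zero for $\lambda\in\Lambda_v(u)$, since $\sqrt m\ge M$. By assumption, $\int e(\Lambda_v(u))\ge d\theta+\eta$. In the design case, this contradicts Proposition~\ref{prop:limit}.

In the list case we use the partition argument of Chen and Zhang~\cite{CZ25}. The elements $f_0=0,f_1,\dots,f_d$ are distinct. Let $I_v$ be a largest block of $\Lambda_v(u)$, chosen by a fixed rule. We prove by induction that every nonempty $S\subseteq\{0,\dots,d\}$ satisfies
\[
 \int(|I_v\cap S|-1)_+\le(|S|-1)\theta .
\]
The case $S=\{0,\dots,d\}$ is the desired contradiction, and the case $|S|=1$ is trivial.

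Let the $f_i$ with $i\in S$ have affine dimension $d'\ge1$ over $\kappa$. Choose a full flag of affine subspaces spanned by them. Partition $S$ into nonempty sets $S_0,\dots,S_{d'}$ according to the first member of the flag that contains $f_i$. Points taken from different parts are affinely independent. If $V_v$ is the $\kappa$-span of the differences $f_i-f_j$ with $i,j\in I_v\cap S$, it follows that
\[
 (|I_v\cap S|-1)_+\le\dim V_v+\sum_{l=0}^{d'}(|I_v\cap S_l|-1)_+ .
\]
Proposition~\ref{prop:limit}, applied to a basis of the span of all differences within $S$, gives $\int\dim V_v\le d'\theta$. By induction, the sum contributes at most $(|S|-d'-1)\theta$.
\end{proof}

\section{Explicit instantiation}\label{sec:maps}

It remains to find maps with many split values. For general fields we use isogenies, following an idea of Ben-Sasson, Carmon, Kopparty and Levit~\cite{BCKL23}.

\begin{lemma}\label{lem:maps}
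Fix integers $g,D\ge1$. Let $n\ge g$, and let $\F_q$ have characteristic $p$.
\begin{enumerate}
\item[(i)] If $q\ge pDn$, there is a polynomial $\pi$ of degree $h$, with $n\le gh\le pn$, that has $D$ split values. These values, and any given point above them, can be computed in time $O_{p,D}(1)\poly(\log q)$.
\item[(ii)] If $q\ge C_Dn$, one can find in time $\poly(q)$ a rational function $\pi$ of degree $h$, with $n\le gh\le16n$, together with $D$ split values.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $h$ be the least power of $p$ with $gh\ge n$. Let $H\subseteq\F_q$ be an $\F_p$-subspace of size $h$, and put $\pi=\prod_{a\in H}(X-a)$. Its fibers in $\F_q$ are the $q/h\ge D$ cosets of $H$. Adjoining a basis vector $a$ to $H$ replaces $\pi$ by $\pi^p-\pi(a)^{p-1}\pi$, so $\pi$ can be evaluated in the stated time.

For (ii), put $h_0=\lceil n/g\rceil$. Choose an integer $c$ prime to $p$, taking $c\in\{h_0,h_0+1\}$ if $h_0\le\sqrt q$, and $c\in\{\lfloor q/(2h_0)\rfloor-1,\lfloor q/(2h_0)\rfloor\}$ otherwise. Then $c\le2\sqrt q$, so the interval $[q+1-2\sqrt q,\,q+1+2\sqrt q]$ contains two consecutive multiples of $c$. One of them, say $N$, has $q+1-N$ prime to $p$. Every such integer in this interval is the number of points of an elliptic curve $E$ over $\F_q$~\cite[Theorem~4.1]{Wat69}.

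Put $h=c$ in the first case and $h=N/c$ in the second. For large $C_D$ we have $q/2\le N\le2q$ and $h_0\le h\le8h_0$, so $n\le gh\le16n$. The abelian group $E(\F_q)$ has a subgroup $H$ of order $h$. The isogeny $\varphi:E\to E/H$ induces a rational function $\pi$ of degree $h$ on $x$-coordinates. If $P\in E(\F_q)$ and $2\varphi(P)\ne0$, then the points of $P+H$ have $h$ distinct finite $x$-coordinates, so $x(\varphi(P))$ is split. This gives at least $(N/h-4)/2\ge D$ split values. Exhaustive search finds $E$ and $H$, and V\'elu's formulas give $\pi$, all in time $\poly(q)$.
\end{proof}

\end{document}
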